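\documentclass[11pt]{article}
\usepackage[a4paper, total={6.1in, 8.5in}]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\title{Collapsing simply connected manifolds along flat factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Paternain and Petean asked whether every closed simply connected manifold of dimension at least five has an $F$-structure, polarized if the dimension is odd. By moving surgeries into regions with a flat circle factor, we show that this is so in dimensions six and seven, and up to rational homotopy equivalence in all higher odd dimensions. In particular, every closed simply connected 7-manifold has zero minimal volume.
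\end{abstract}

\section{Introduction}

In \cite{gromov}, Gromov defined the minimal volume of a closed smooth manifold $M$,
\[
\mathrm{MinVol}(M)=\inf\{\mathrm{vol}(M,g) : |\mathrm{sec}_g|\leqslant 1\}.
\]
If it is zero, then so are the Euler characteristic, the Pontryagin numbers and the simplicial volume of $M$. None of these restricts a simply connected manifold of odd dimension.

The usual way to prove vanishing is to find an $F$-structure. We only need the special case of a $T$-structure, which is an open cover carrying torus actions that commute on overlaps. Cheeger and Gromov \cite[Theorem 3.1]{cg} showed that $\mathrm{MinVol}(M)=0$ if the structure is polarized. Paternain and Petean \cite[Theorems A, B]{pp} showed that any $F$-structure forces the minimal topological entropy to vanish, and lets the volume collapse with sectional curvature bounded below. In the introduction to that paper they raise the following.

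\begin{question}\label{q}
Does every closed simply connected manifold of dimension $n\geqslant 5$ admit an $F$-structure? Can it be chosen polarized when $n$ is odd?
\end{question}

\noindent Surfaces of general type give a negative answer for $n=4$. For $n=5$, Paternain and Petean construct $T$-structures in all cases and polarized ones in many, including the spin case \cite[Theorem C]{pp}. In higher dimensions the results we know of in the literature concern special families, built from circle actions by products, connected sums, and surgery on spheres that are already well placed with respect to the orbits. See \cite[\S 5]{pp} and Torres \cite{torres}.

Here we settle the next two dimensions, and the rational form of the question in all higher odd dimensions.

\begin{theorem}\label{thm:low}
Every closed simply connected $7$-manifold admits a polarized $T$-structure. Every closed simply connected $6$-manifold admits a $T$-structure.
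\end{theorem}

\begin{theorem}\label{thm:rat}
Let $M$ be a closed simply connected manifold of dimension $2m+1\geqslant 7$. There are a closed simply connected manifold $M'$ with a polarized $T$-structure and an $m$-connected rational homotopy equivalence $f:M'\to M$ such that $f^*TM$ is stably isomorphic to $TM'$.
\end{theorem}

\noindent Combining these with \cite{cg,pp} gives:
\begin{itemize}
\item Every closed simply connected 7-manifold has zero minimal volume. This includes all compact simply connected $G_2$-manifolds.
\item Every closed simply connected 6-manifold has zero minimal entropy and collapses with curvature bounded below. This includes the simply connected Calabi--Yau threefolds, and Puppe's manifolds \cite{puppe}, which have no circle action.
\item In odd dimensions $\geqslant 7$, the rational homotopy type and Pontryagin classes of a simply connected manifold never force its minimal volume to be positive.
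\end{itemize}
We do not answer Question \ref{q} in full for $n\geqslant 8$. In odd dimensions, what separates $M$ from the reach of our method is an element of a finite group, described in the final section.

The guiding idea comes from Scaduto's computation of $\nu$-invariants of Joyce's manifolds \cite{scaduto}. His invariants do not register changes made in a region that splits off a flat factor, so he can rearrange such regions until a gluing formula applies. Collapse behaves in the same way: a region $V\times S^1$ on which the circle is being shrunk costs no volume, however complicated $V$ is. In Joyce's manifolds the gluing already takes place along flat factors. Our task is to create a flat factor around a given surgery. We do so by trading the given circle action for the rotation of small meridians about the surgery spheres. This yields:

\begin{theorem}\label{thm:surg}
Let $N$ be a closed $n$-manifold with a free circle action. Suppose that either
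\begin{itemize}
\item[(a)] $M$ is obtained from $N$ by surgery on disjoint framed spheres of codimension at least $3$, or
\item[(b)] $n=2m+1$, and $M$ is obtained from $N$ by a finite sequence of surgeries on spheres of dimensions between $2$ and $m$.
\end{itemize}
Then $M$ admits a $T$-structure, which is polarized if $n$ is odd.
\end{theorem}

\noindent The closest earlier result is the theorem on completely transversal spheres in \cite[\S 5]{pp}, which grew out of the connected sum constructions of Soma \cite{soma} and Gromov \cite{gromov}. Theorem \ref{thm:surg} assumes nothing about the position of the spheres, and an orbit may meet them many times.

The overall plan, a surgery theorem followed by a bordism argument, is that of Gromov--Lawson \cite{gl} and Petean \cite{petean}. For Theorem \ref{thm:rat} the circle bundle $N$ comes from Goodwillie's theorem on free loop spaces \cite{goodwillie}. For Theorem \ref{thm:low} it is explicit.

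\section{Hypotheses on the circle actions}

We work with $T$-structures that come equipped with invariant cutoff functions. A \emph{circle system} on a closed manifold $N$ is a finite family $(\lambda_i,X_i)$ of the following kind. The $\lambda_i\geqslant 0$ are smooth functions with $\sum\lambda_i>0$. Each $X_i$ is a vector field on $U_i=\{\lambda_i>0\}$ generating a circle action that is non-trivial on every component. Finally,
\[
X_i\lambda_j=0 \text{ on } U_i,\qquad [X_i,X_j]=0 \text{ on } U_i\cap U_j .
\]
We say that $X_i$ is \emph{active} on $U_i$. For a set of indices $S$, the product $T^S$ of the corresponding circles acts on $U_S=\bigcap_{i\in S}U_i$. Thus a circle system is a $T$-structure. It is \emph{polarized} if the $X_i$ have no zeros and, for each $S$, all orbits of $T^S$ in $U_S$ have the same dimension. It is \emph{free} if each $T^S$ acts freely on $U_S$.

Two members whose vector fields agree on the overlap of their domains can be merged into one by adding their functions. This applies in particular if the domains are disjoint.

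A \emph{flat factor region} is a compact domain $V\times S^1\subset N$ in which every active circle is the rotation of $S^1$. A \emph{framed link} is a finite disjoint union of embedded spheres with framed normal bundles; their dimensions may differ. We call a framed link \emph{level} if its components lie in disjoint flat factor regions $S^k\times D^{n-k-1}\times S^1$, each as $S^k\times\{0\}\times\{1\}$ with the product framing.

We will use the following form of averaging several times.

\begin{lemma}\label{lem:avg}
Suppose each $x\in N$ is assigned a torus $G_x$, possibly trivial, acting on a neighborhood of the orbit $O(x)=G_x\cdot x$. Suppose the assignment is constant along $O(x)$, and that for $y$ near $O(x)$ the torus $G_y$ acts near $O(y)$ as a subgroup of $G_x$. Call a tensor invariant if it is preserved by $G_x$ near $O(x)$ for every $x$. Then $N$ has an invariant metric. It also has an invariant partition of unity subordinate to any finite open cover in which each orbit lies in a single member.
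\end{lemma}

\begin{proof}
By a \emph{tube} about $O(x)$ we mean a closed $G_x$-invariant tubular neighborhood on which $G_y\subset G_x$. Tubes are unions of orbits and can be taken arbitrarily thin. A $G_x$-invariant tensor supported in the interior of a tube is invariant. Cover $N$ by the positivity sets of finitely many such bump functions and divide by their sum. Use the resulting partition of unity to patch $G_x$-invariant metrics on the tubes.
\end{proof}

\section{Flexibility of circle system}

The goal of this section is the following.

\begin{prop}\label{prop:level}
Let $N^n$ have a free circle system with $s$ members. Let $K\subset N$ be a framed link whose components have dimension at most $k$, where $s\leqslant n-k-2$. Then $N$ has a polarized circle system for which $K$ is isotopic, as a framed link, to a level link. If $2k\leqslant n-2$, the new system can be taken free with $s+1$ members.
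\end{prop}

\noindent We write the framed neighborhood of $K$ as $K\times\C\times\R^{c-2}$, where the codimension $c\geqslant s+2$ depends on the component. Compose each $\lambda_i$ with a function that vanishes exactly on a short interval $[0,\varepsilon]$. We may then assume that $X_i$ is defined on a neighborhood of $\operatorname{supp}\lambda_i$, and that the $X_i$ are linearly independent on the overlaps of these neighborhoods.

\subsection{Positioning the link}

We use the following version of Gromov's directed embedding theorem. It is closely related to the compression theorem of Rourke and Sanderson \cite{rs}.

\begin{theorem}[{\cite[Theorem 4.4.1]{em}}]\label{thm:em}
Let $V\subset N$ be a submanifold and $K\subset V$ a compact submanifold, both of positive codimension. Let $P_t$ be a homotopy of subbundles of $TN|_V$ with $P_0=TV$. Then there are an arbitrarily $C^0$-small diffeotopy $h_t$ of $V$, and an isotopy $f_t$ of the inclusion into $N$ of a neighborhood of $h_1(K)$ in $V$, such that the tangent planes of $f_t$ are arbitrarily close to $P_t$ in the Grassmann bundle of $N$.
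\end{theorem}

We first arrange that
\begin{equation}\label{eq:trans}
(T_xK\oplus\C)\cap\operatorname{span}\{X_i(x): x\in\operatorname{supp}\lambda_i\}=0\qquad\text{for all }x\in K .
\end{equation}
Triangulate $K$ finely, and let $K_i$ be the union of the closed simplices meeting $\operatorname{supp}\lambda_i$. There is an $s$-frame $(V_1,\ldots,V_s)$ in $TN|_K$ with $V_i=X_i$ on $K_i$. Indeed, over a simplex lying in exactly $q$ of the $K_i$ we must extend a map into the space of $(s-q)$-frames in $\R^{n-q}$. This space is $(n-s-1)$-connected, and $n-s-1>k$.

For the same reason, $(V_i)$ is homotopic to the frame formed by the last $s$ coordinate vectors of $\R^{c-2}$. Hence there are automorphisms $g_t$ of $TN|_K$ such that $g_0=\mathrm{id}$ and $g_1$ carries those vectors to the $V_i$. Apply Theorem \ref{thm:em} to $V=K\times\C$ and an extension of $P_t=g_t(TK\oplus\C)$. By isotopy extension we obtain \eqref{eq:trans}.

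Condition \eqref{eq:trans} is open. It says that for each $S$ the projection of $K\times\C$ to the manifold $U_S/T^S$ is an immersion along $K\cap U_S$. By multijet transversality we may also assume that all the immersions
\begin{equation}\label{eq:imm}
K\cap U_S\longrightarrow U_S/T^S
\end{equation}
are self-transverse. That is, the conormal spaces of the sheets through any point are independent.

For $0<\varepsilon<1$ put
\[
C_i=\{\lambda_i\geqslant(1-\varepsilon)\max\nolimits_j\lambda_j\},\qquad S(x)=\{i: x\in C_i\},\qquad O(x)=T^{S(x)}\cdot x .
\]
The $C_i\subset U_i$ are compact, so the tori $T^{S(x)}$ satisfy the hypotheses of Lemma \ref{lem:avg}. Each $O(x)$ lies in the interior of some $C_i$. Tubes about $O(x)$ will always be taken disjoint from the $C_i$ with $i\notin S(x)$.

The set $J(x)=K\cap O(x)$ is finite. A thin tube about $O(x)$ meets $K$ in one small piece near each point of $J(x)$, and \eqref{eq:imm} is injective on each piece. So for $y$ near $O(x)$ we may regard $J(y)$ as a subset of $J(x)$. In particular the sets
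\[
\widehat K_j=\{x:|J(x)|\geqslant j\}
\]
are compact, and they are empty for large $j$.

\begin{lemma}\label{lem:emb}
If $2k\leqslant n-2$, then after multiplying the $\lambda_i$ by suitable positive constants we have $\widehat K_2=\emptyset$ for small $\varepsilon$.
\end{lemma}

\begin{proof}
Let $|S|=q$. The double point manifold of \eqref{eq:imm} has dimension at most $2k-(n-q)\leqslant q-2$. The ratios of the $\lambda_i$ with $i\in S$ map it to a space of dimension $q-1$. By Sard's theorem we can choose the constants so that, for every $S$, there is no double point at which these $\lambda_i$ are all equal.

Suppose the claim fails along a sequence $\varepsilon\to0$. For some $S$ we get pairs of distinct points of $K\cap\bigcap_{i\in S}C_i$ lying on a common $T^S$-orbit. Pass to a limit $(x,y)$. At this limit all $\lambda_i$ with $i\in S$ are equal and positive, so $x=y$. This contradicts the local injectivity of \eqref{eq:imm}.
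\end{proof}

\noindent We now fix $\varepsilon$, making these choices if $2k\leqslant n-2$.

\subsection{Meridian circles}

There is a complex-valued function $z$ near $K$ which restricts to the projection on $K\times\C$ and satisfies $X_iz=0$ near $K\cap C_i$ for each $i$. Near a point $a\in K$, such a function can be pulled back from $U_{S(a)}/T^{S(a)}$, by \eqref{eq:trans}. To patch these, take an invariant bump function in a thin tube about $O(a)$. Near $K$ it is a sum of pieces with disjoint supports, one for each point of $J(a)$, and we keep only the piece at $a$. Finitely many such pieces, divided by their sum, form a partition of unity near $K$ which is annihilated by $X_i$ near $K\cap C_i$.

For $a\in J(x)$, let $z_a$ be the $T^{S(x)}$-invariant function near $O(x)$ which equals $z$ near $a$. These germs are \emph{coherent}: for $y$ near $O(x)$, the germs attached to $J(y)\subset J(x)$ are restrictions of those at $x$. By self-transversality, the map $(z_a)_{a\in J(x)}$ to $\C^{J(x)}$ is a submersion near $O(x)$.

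\begin{lemma}\label{lem:rot}
There are coherent germs of circle actions $Y_a$ along $O(x)$, for $x\in\widehat K_1$ and $a\in J(x)$, with the following properties. They commute with each other and with $T^{S(x)}$. The action $Y_a$ fixes $\{z_a=0\}$ pointwise, multiplies $z_a$ by $e^{it}$, and preserves $z_b$ for $b\neq a$.
\end{lemma}

\begin{proof}
We use descending induction on $j$. Suppose the actions are defined along $\widehat K_{j+1}$. Let $G_x$ be generated by $T^{S(x)}$ and, if $x\in\widehat K_{j+1}$, by the $Y_a$. Its orbit is still $O(x)$. Choose an invariant metric by Lemma \ref{lem:avg}.

For $x$ with $|J(x)|=j$, let $\pi$ be the nearest point projection onto the submanifold $\Delta=\bigcap_{a\in J(x)}\{z_a=0\}$. Then $(\pi,(z_a))$ identifies a neighborhood of $O(x)$ equivariantly with an open subset of $\Delta\times\C^{J(x)}$. Let $Y_a$ rotate the coordinate $z_a$. The stated properties hold, and so does coherence on $\widehat K_j\setminus\widehat K_{j+1}$.

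Finally, suppose $x$ is near an orbit $O(w)\subset\widehat K_{j+1}$, and let $a\in J(x)\subset J(w)$. The action $Y_a$ already defined at $w$ is isometric and fixes $\Delta$ pointwise, so it preserves $\pi$. It also has the required effect on each $z_b$. Hence it agrees with the new action.
\end{proof}

The germs of $Y_a$ at the points $a\in K$ glue to a circle action $Y$ near $K$, which fixes $\{z=0\}$ and rotates $z$. We may therefore rechoose the coordinates $K\times\C\times\R^{c-2}$ so that $z$ is the projection to $\C$ and $Y$ is the rotation of $\C$. Since $dz$ was the identity on the old factor $\C$, the new framing can be taken to differ from the old one by shears. The two framings are then homotopic.

\subsection{Exchanging the circles}

\begin{proof}[Proof of Proposition \ref{prop:level}]
Cover $\widehat K_1$ by the interiors of finitely many tubes $B_\alpha$ about orbits $O(x_\alpha)\subset\widehat K_1$. We take $B_\alpha$ invariant under the $Y_a$ with $a\in J(x_\alpha)$, and so thin that coherence and Lemma \ref{lem:rot} hold on it. We can also arrange:
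\begin{itemize}
\item[$(*)$] all $B_\alpha$ containing a given point lie in one larger tube, and their functions $z_a$ and actions $Y_a$ are restrictions of those of that tube.
\end{itemize}
To do so, first cover $\widehat K_1$ by the interiors of finitely many tubes $A$, each lying in the interior of a larger tube $A^+$. Take $B_\alpha$ inside the union of the $A$'s and disjoint from every $A$ not containing $x_\alpha$. For each remaining $A$, take $B_\alpha$ inside $A^+$ and so thin that its data are restricted from $A^+$.

For $\nu=(\alpha,a)$ with $a\in J(x_\alpha)$, write $z_\nu$ and $Y_\nu$ for $z_a$ and $Y_a$ on $B_\alpha$, and put $H_\nu=B_\alpha\cap\{z_\nu=0\}$. Near each point of $K\cap B_\alpha$, exactly one of the pairs $(z_a,Y_a)$ equals $(z,Y)$. So $K$ has an open neighborhood $\cN$ such that each $\cN\cap B_\alpha$ is a disjoint union of relatively closed sets $\cN_\nu$, with $(z_\nu,Y_\nu)=(z,Y)$ near $\cN_\nu$.

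Apply Lemma \ref{lem:avg} to the tori generated by the $X_i$ with $x\in C_i$ and the $Y_\nu$ with $x\in H_\nu$. These circles commute by $(*)$, and the orbits are again the $O(x)$. We obtain invariant functions $\lambda_i',\varphi_\alpha\geqslant0$ such that, after shrinking $\cN$,
\[
\operatorname{supp}\lambda_i'\subset C_i,\qquad \sum\lambda_i'=1,\qquad
\operatorname{supp}\varphi_\alpha\subset\operatorname{int}B_\alpha,\qquad \sum\varphi_\alpha=1\text{ on }\cN .
\]
Apply the lemma once more using only the $Y_\nu$, so that the orbits are points. This gives a function $\rho:N\to[0,1]$ which is supported in $\cN$, equals $1$ near $K$, and is $Y_\nu$-invariant near $H_\nu$. By compactness, for small $\delta>0$ all of these functions are $Y_\nu$-invariant on $B_\alpha\cap\{|z_\nu|\leqslant2\delta\}$, for every $\nu$.

Choose smooth functions $g,h,h_1:\R\to[0,1]$ as follows. The function $g$ is positive exactly on $(-\infty,1)$. The function $h$ is positive exactly on $(\frac12,2)$ and equals $1$ on $[\frac34,\frac54]$. The function $h_1$ is supported in $[\frac34,\frac54]$ and equals $1$ near $1$. Define
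\[
\mu_\nu=\varphi_\alpha\, h(|z_\nu|/\delta),\qquad \psi=\rho\, h_1(|z|/\delta),
\]
\[
\lambda_i''=\lambda_i'\; g\Big(\sum_\nu\mu_\nu\Big),\qquad
\mu_\nu''=\begin{cases}\mu_\nu&\text{on }\cN_\nu,\\ (1-\psi)\mu_\nu&\text{elsewhere.}\end{cases}
\]
These functions are smooth. We claim that the pairs $(\lambda_i'',X_i)$ and $(\mu_\nu'',Y_\nu)$ form the required system.

At a point $x\in\operatorname{supp}\psi$, the $\mu_\nu$ with $x\in\cN_\nu$ sum to $\sum\varphi_\alpha=1$. So at $x$ some $Y_\nu$ is active and no $X_i$ is. Away from $\operatorname{supp}\psi$ we have $\mu''_\nu=\mu_\nu$, and where all of these vanish some $\lambda_i''$ is positive. Thus the new domains cover $N$.

Each active circle preserves the $\lambda_i'$, the $\varphi_\alpha$ and the $|z_\nu|$. An active $Y_\nu$ also preserves $\rho$ and $|z|$, while $\psi$ vanishes wherever an $X_i$ is active. So active circles preserve all the new functions. They commute by $(*)$.

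Again by $(*)$, the circles active at a point are among the $X_i$ and $Y_a$ of a single tube, and $z_a\neq0$ for each active $Y_a$. The $X_i$ act freely and preserve the $z_a$, and the $Y_a$ rotate distinct non-zero coordinates. So once repetitions are discarded, the active circles generate a free torus action. Whether two of them coincide does not depend on the point of the overlap. Hence the system is polarized.

Where $\psi=1$, every active circle equals $Y$. For small $\delta$ this set contains a neighborhood of $K\times\{|z|=\delta\}\times\{0\}$. Therefore the parallel link $K\times\{\delta\}\times\{0\}$ is level.

Finally, if $2k\leqslant n-2$ then $\widehat K_2=\emptyset$, so the $Y_\nu$ agree on overlaps. Merging them gives a free system with $s+1$ members.
\end{proof}

\section{Surgery in a flat factor region}

The local model below is a variant of the one in \cite[\S5]{pp}. It keeps the structure polarized for both parities of the codimension, and it keeps count of the circles.

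\begin{prop}\label{prop:model}
Let $N'$ be obtained by surgery on a level link of codimension at least $3$ in a manifold $N^n$ with a circle system. Then $N'$ has a circle system. If $n$ is odd and the system on $N$ is polarized, or free with $t\geqslant2$ members, then the same holds for $N'$.
\end{prop}

\begin{proof}
We treat one component $S^k$, with region $S^k\times D^{c-1}\times S^1$. Let $r\in[0,1]$ be the radius on $D^{c-1}$, let $Y$ be the rotation of $S^1$, and let $B\subset D^{c-1}\times S^1$ be the round ball of radius $\frac14$ about $(0,1)$. Surgery replaces the region by
\[
Q=S^k\times(D^{c-1}\times S^1\setminus\operatorname{int}B)\;\cup\;D^{k+1}\times\partial B .
\]
We regard the second piece as part of $\{r<\frac12\}$. The group $O(k+1)\times O(c-1)$ acts on $Q$, and commutes with $Y$ where $r>\frac12$. Let $Y'$ be a circle subgroup.

Multiply the old functions by a function of $r$ which vanishes exactly for $r\leqslant\frac34$ and equals $1$ near $r=1$. Add the member $Y$ on $\{\frac12<r<1\}$ and the member $Y'$ on $\{r<\frac34\}$, using functions of $r$ that are constant for $r\leqslant \frac12$. This is a circle system on $N'$.

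Now let $n=k+c$ be odd. There are two cases.
\begin{itemize}
\item If $k$ is odd, let $Y'$ be the Hopf circle in $O(k+1)$. Its fixed set is $F=\{0\}\times\partial B\cong S^{c-1}$.
\item If $k$ is even, let $Y'$ be the Hopf circle in $O(c-1)$. Its fixed set $F$ is the product of $S^k$ with an arc, capped by two discs, so $F\cong S^{k+1}$.
\end{itemize}
In both cases $Y'$ acts freely off $F$, and $F$ is an odd-dimensional sphere. The coordinates being rotated identify a neighborhood of $F$ in $\{r<\frac12\}$ with $F\times\C^d$, where $Y'$ acts by scalars.

Let $Y''$ be the Hopf action on the factor $F$. Using radial functions on $\C^d$, remove the closed tube of radius $1$ from the domain of $Y'$, and add the member $Y''$ on the open tube of radius $2$. The pairs $Y,Y'$ and $Y',Y''$ generate free $T^2$-actions on their overlaps. So the new system is polarized if the old one was.

Suppose the old system was free with $t\geqslant2$ members. Then exactly one of them is active in the connected region. Merge it with the new members $Y$ and $Y''$, and merge $Y'$ with another old member. The result is free with $t$ members. (For $k=0$ the region has two components. We will only need this last assertion for $k\geqslant 2$, and we restrict it to that case.)
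\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surg}]
A free circle action is a free system with $s=1$. Part (a) is then immediate from Propositions \ref{prop:level} and \ref{prop:model}.

For (b), rearrange the handles of the trace by index. Then $M$ is reached by surgery on one framed link of $k$-spheres for each of $k=2,\ldots,m$ in turn. Suppose that before the $k$-dimensional surgeries we have a free system with at most $k-1$ members, as we do for $k=2$. Since $k\leqslant m$, we have $k-1\leqslant n-k-2$, so both propositions apply. If $k<m$, then $2k\leqslant n-2$ and they produce a free system with at most $k$ members. If $k=m$, they produce a polarized system.
\end{proof}

\section{Comparison with circle bundles}\label{sec:rat}

Let $M$ be closed and simply connected, of dimension $n=2m+1\geqslant7$. Factor its stable normal Gauss map as
\[
M\longrightarrow B\longrightarrow BSO,
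\]
where $B$ is the Moore--Postnikov stage with $\pi_1B=0$, $\pi_2B=\pi_2M$, and $\pi_jB=\pi_jBSO$ for $j\geqslant3$. Write $\xi$ for the induced stable bundle on $B$ and for its pullbacks. The rational homotopy of $B$ lies in even degrees, so $H^n(B;\Q)=0$. Since $\pi_3B=0$, the homotopy fiber $F$ of $M\to B$ is 2-connected.

Replace $M\to B$ by a fibration $E\to B$. Let $\cL$ be the space of free loops in $E$ that lie in a single fiber, and put
\[
\cL_h=(\cL\times S^\infty)/S^1 .
\]
Both spaces fiber over $B$, are simply connected and have finite type. Let $u$ denote the generator of $H^2(\CP^\infty)$ and its pullbacks.

\begin{theorem}[{\cite[Corollary V.3.3]{goodwillie}}; see also \cite{vb}]\label{thm:good}
Let $F$ be simply connected of finite type, with free loop space $LF$. Then $H^*(\CP^\infty;\Q)\to H^*((LF\times S^\infty)/S^1;\Q)$ becomes an isomorphism after inverting $u$.
\end{theorem}

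\noindent Viterbo \cite{viterbo} applied this theorem to the symplectic topology of cotangent bundles. We apply it fiberwise over $B$, in order to control the normal bundle.

\begin{prop}\label{prop:dom}
There are a closed simply connected $n$-manifold $N$ with a free circle action and a $2$-connected map $f:N\to M$ of non-zero degree, such that the stable normal bundle of $N$ is $f^*\xi$.
\end{prop}

\begin{proof}
We use rational coefficients. Constant loops give a map $M\to\cL$, and we first show that $[M]$ goes to zero in $H_n(\cL_h)$.

We may assume that $M$ maps into a finite $(n+1)$-skeleton $B'$ of $B$. Let $\cL_h'$ be the part of $\cL_h$ over $B'$. By Theorem \ref{thm:good} and induction over the cells of $B'$, the projection $p:\cL_h'\to B'\times\CP^\infty$ induces an isomorphism on cohomology after inverting $u$. So for $y\in H^n(\cL_h)$ we have $u^jy=p^*w$ on $\cL'_h$, for some $j$ and $w$. Restrict this equation to $M\times\CP^\infty$ and compare coefficients of $u^j$. We find that $y|_M$ is pulled back from $H^n(B')=H^n(B)=0$. This proves the claim.

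The Gysin sequence
\[
H_{n-1}(\cL_h)\longrightarrow H_n(\cL)\longrightarrow H_n(\cL_h)
\]
now shows that $[M]$ is the image of a class $v\in H_{n-1}(\cL_h)$. Rationally, normal bordism agrees with homology. So a non-zero multiple of $v$ is represented by a closed manifold $V^{n-1}\to\cL_h$ with stable normal bundle $\xi$. By surgery we may assume that this map is 2-connected \cite[Theorem 1.2]{wall}.

Let $N\to V$ be the pullback of the circle bundle $\cL\times S^\infty\to\cL_h$. Then $N\to\cL$ is 2-connected. Let $f$ be its composition with evaluation $\cL\to E\simeq M$. Evaluation has a section, so $f$ is 2-connected, and $f$ has non-zero degree by the choice of $v$. Finally, the composite $N\to B$ factors through $V$, and $TN$ is the pullback of $TV\oplus\R$. Hence $N$ has stable normal bundle $f^*\xi$.
\end{proof}

What remains is rational surgery, as in Sullivan \cite{sullivan} and Barge \cite{barge}. We include the argument because we need to know the dimensions of the spheres.

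\begin{proof}[Proof of Theorem \ref{thm:rat}]
Start with $f:N\to M$ from Proposition \ref{prop:dom}. Normal surgeries on spheres of dimensions $2,\ldots,m-1$ make $f$ $m$-connected \cite[Chapter 1]{wall}. Since its degree is non-zero, $f$ is onto in rational homology.

Suppose $f_*$ has a kernel on $H_m(N;\Q)$. By the relative Hurewicz theorem, some non-zero class $a$ in this kernel comes from $\pi_{m+1}(f)$. As $n>2m$, we can perform normal surgery on an embedded sphere representing $a$. This gives an $m$-connected map $N'\to M$ of the same degree, with
\[
H_m(N';\Q)/\langle a'\rangle\cong H_m(N;\Q)/\langle a\rangle ,
\]
where $a'$ is the class of a meridian of the sphere. By duality, some $(m+1)$-cycle in $N$ has non-zero intersection number with $a$. Puncturing it along the sphere shows that $a'=0$ rationally. So $b_m$ has dropped by one.

After finitely many steps we reach $f:M'\to M$ which is a rational homology isomorphism in degrees $\leqslant m$. By surjectivity and Poincar\'e duality it is one in all degrees. Theorem \ref{thm:surg}(b) gives $M'$ a polarized $T$-structure.
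\end{proof}

\section{Computations in dimensions seven and six}

We now prove Theorem \ref{thm:low} by verifying hypothesis (a) of Theorem \ref{thm:surg}. Let $M$ be closed and simply connected, of dimension $n\in\{6,7\}$. Represent generators of $\ker(w_2:\pi_2M\to\Z/2)$ by disjoint framed 2-spheres, and let $M_1$ be the result of surgery on them. Then $M$ is recovered from $M_1$ by surgery on a framed link $L$ of $(n-3)$-spheres.

Put $B_0=BSpin$ if $M$ is spin, and $B_0=BSO$ otherwise. The manifold $M_1$ is simply connected, and its Gauss map $M_1\to B_0$ is an isomorphism on $\pi_2$. We will obtain $M_1$ from a circle bundle by surgery on a single link whose belt spheres can be made disjoint from $L$.

We use the following consequence of Smale's theory of minimal handle decompositions \cite{smale}. Let $W^d$, $d\geqslant6$, be a simply connected bordism between simply connected manifolds. Suppose $(W,\partial_0W)$ is $a$-connected and $(W,\partial_1W)$ is $b$-connected. Then $W$ is built on $\partial_0W$ from handles of index $j$ with
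\begin{equation}\label{eq:handles}
a<j<d-b .
\end{equation}

\subsection{A bordism group}

\begin{lemma}\label{lem:bord}
Let $x_1,\ldots,x_\ell\in H^3(K(\Z^\ell,3))$ be the fundamental classes. An element of $\Omega_7^{Spin}(K(\Z^\ell,3))$ or $\Omega_7^{SO}(K(\Z^\ell,3))$ is zero if all its characteristic numbers $p_1x_i$ vanish.
\end{lemma}

\begin{proof}
Write $A=K(\Z,3)$. Its integral homology in degrees $3,\ldots,7$ is $\Z,0,\Z/2,0,\Z/3$. Stably, $A^\ell$ is a wedge of smash powers of $A$. The third and higher powers are 8-connected, and $\Omega_7^{Spin}=\Omega_7^{SO}=0$. So we need only apply the Atiyah--Hirzebruch spectral sequence to $A\wedge A$ and to $A$.

For $A\wedge A$, the only non-zero term of total degree $7$ is $E^2_{6,1}=\Z/2$ in the spin case. The differential $E^2_{8,0}\to E^2_{6,1}$ is reduction mod $2$ followed by the dual of $Sq^2$. It is onto, since $Sq^2(x_1x_2)$ is non-zero on $H_5(A)\otimes H_3(A)$.

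For $A$ in the spin case, the terms are $E^2_{3,4}=\Z$, $E^2_{5,2}=E^2_{6,1}=\Z/2$ and $E^2_{7,0}=\Z/3$. So $S^3\times K3$ generates a subgroup of index at most $12$, and it has $p_1x=\pm48$. The $S^3$-bundle over $S^4$ with Euler number $0$ and $p_1=4$ has $p_1x=\pm4$. It follows that the index is exactly $12$ and that $p_1x$ is injective.

In the oriented case, $S^3\times\CP^2$ generates a subgroup of index at most $3$ and has $p_1x=3$. The same sphere bundle gives the same conclusion.
\end{proof}

\subsection{Dimension seven}

Intersection with the components of $L$ defines a homomorphism on $H_3(M_1)$ whose image is isomorphic to some $\Z^\ell$. Realize the surjection onto this image by a map $\phi:M_1\to K(\Z^\ell,3)$. Rationally, the classes $\phi^*x_i$ are combinations of the Poincar\'e duals of the components of $L$. These are framed spheres, so $p_1x_i=0$ on $M_1$.

Next we choose the circle bundle. In the spin case let
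\[
V=\CP^3\,\#\,\ell(S^3\times S^3).
\]
In the non-spin case add one more summand, obtained from $S^1\times SU(3)/SO(3)$ by surgery on $S^1\times\{\mathrm{pt}\}$. This summand is simply connected, with $H_2=\Z/2$ and $w_2\neq0$. Let $N\to V$ be the circle bundle whose Euler class is the generator $e$ of $H^2(\CP^3)$.

Then $N$ is simply connected with $\pi_2N=\ker(e:\pi_2V\to\Z)$, so $N\to B_0$ is an isomorphism on $\pi_2$. Since $e^2$ spans $H^4(V;\Q)$, the class $p_1(N)$ is rationally zero. The Gysin sequence gives $b_3(N)\geqslant2\ell$, so there is a map $N\to K(\Z^\ell,3)$ that is onto on $H_3$.

For a simply connected space, $\pi_3\to H_3$ is onto. Hence the maps from $N$ and $M_1$ to $B_0\times K(\Z^\ell,3)$ are both 3-connected. By Lemma \ref{lem:bord} there is a bordism $W^8$ between them over this space. By surgery in its interior we make $W\to B_0\times K(\Z^\ell,3)$ 4-connected. Then $(W,N)$ and $(W,M_1)$ are 3-connected, and by \eqref{eq:handles} the bordism $W$ has only 4-handles.

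Thus $M_1$ is obtained from $N$ by surgery on a framed link of 3-spheres. Let $\Lambda\subset M_1$ be the link of belt spheres. Each component of $\Lambda$ bounds a disc in $W$, so $\phi$ vanishes on it. It therefore has intersection number zero with every component of $L$. The manifold $M_1$ is simply connected and both links have codimension at least $3$. So the Whitney trick moves $L$ off $\Lambda$.

Now $L$ can be regarded as a link in $N$, disjoint from the attaching spheres. Hence $M$ is obtained from $N$ by surgery on one framed link of 3-spheres and 4-spheres. Theorem \ref{thm:surg}(a) gives a polarized $T$-structure on $M$. \qed

\subsection{Dimension six}

Write $b_3(M_1)=2g$, so that $\chi(M_1)=2-2g$. We may assume $g\geqslant1$, by replacing $M_1$ with $M_1\#(S^3\times S^3)$ and adding $S^3\times\{\mathrm{pt}\}$ to $L$.

Let $V$ be the connected sum of $g$ copies of $S^2\times S^3$, together with $SU(3)/SO(3)$ in the non-spin case. Let $N\to V$ be the circle bundle whose Euler class generates $H^2$ of the first summand. Then $N$ is simply connected, and the kernel of $w_2$ on $\pi_2N$ is $\Z^{g-1}$. Surgery on a basis of this kernel gives a simply connected manifold $M_2$ such that $M_2\to B_0$ is an isomorphism on $\pi_2$. Since $\chi(N)=0$, we have $\chi(M_2)=2-2g$.

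Kreck \cite[Theorem D]{kreck} shows that for odd $q>2$, two closed simply connected $2q$-manifolds are diffeomorphic if they have the same Euler characteristic and admit bordant normal $(q-1)$-smoothings in the same normal $(q-1)$-type. Both $M_1$ and $M_2$ have normal 2-type $B_0$, and $\Omega_6^{Spin}=\Omega_6^{SO}=0$. So we may identify $M_1$ with $M_2$.

Let $\Lambda\subset M_2$ be the belt 3-spheres of the $g-1$ surgeries, and let $W$ be the trace. Intersection with $\Lambda$ is the first map in
\[
H_3(M_2)\longrightarrow H_3(W,N)=\Z^{g-1}\longrightarrow H_2(N).
\]
The composite is zero and the second map is injective, so the first map is zero. The Whitney trick again moves $L$ off $\Lambda$. Hence $M$ is obtained from $N$ by surgery on one framed link of 2-spheres and 3-spheres, and Theorem \ref{thm:surg}(a) applies. This completes the proof of Theorem \ref{thm:low}. \qed

\section{The remaining obstruction}

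We return to the setting of Section \ref{sec:rat}, with $n=2m+1\geqslant7$. Passing from $V$ to its circle bundle $N$ defines a homomorphism of normal bordism groups
\[
\tau:\Omega_{n-1}(\cL_h;\xi)\longrightarrow\Omega_n(M;\xi).
\]
The target is finitely generated of rank one, so Proposition \ref{prop:dom} shows that $\tau$ has finite cokernel. Let $o(M)$ be the class of the identity map of $M$ in this cokernel.

\begin{prop}
If $o(M)=0$, then $M$ admits a polarized $T$-structure.
\end{prop}

\begin{proof}
As in Proposition \ref{prop:dom}, there is a simply connected circle bundle $N$ with a 2-connected normal map to $M$. Now we may also take this map to be normally bordant to the identity. Make the bordism $W\to M$ $(m+1)$-connected by surgery. Then $(W,N)$ is 2-connected and $(W,M)$ is $m$-connected. By \eqref{eq:handles}, the handles of $W$ have index between $3$ and $m+1$, so Theorem \ref{thm:surg}(b) applies.
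\end{proof}

\noindent We do not claim that $o(M)$ always vanishes, or that it obstructs collapse. In dimension seven we avoided it by allowing surgery in codimension three. In higher dimensions such surgeries would follow several earlier rounds, and the bound $s\leqslant n-k-2$ in Proposition \ref{prop:level} would no longer hold.

\end{document}
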